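\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Eb}{\overline{\mathrm{E}}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\En}{\mathcal{E}}

\begin{document}

\title{Spontaneous Localization of a One-Dimensional Fermi Gas\\
at Every Rate of Observation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study free fermions hopping on a ring whose occupation numbers are
observed continuously. We prove that for every nonzero rate of observation
the a posteriori correlations decay faster than any power of the distance,
uniformly in the length of the ring and in the number of particles.
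Consequently the entanglement entropies of all positive orders obey the
area law, and the logarithmic phase proposed for weak observation does not
exist. The proof shows, by time reversal and quantum filtering, that the a
posteriori variance of the transported charge grows sublinearly in time.
The measurement record then detects the displacement of a single particle
on many scales at once.
\end{abstract}

\section{Introduction}

The theory of spontaneous localization is meant to explain why observed
matter loses its coherence over large distances. Belavkin \cite{1} derived
its equations from a Hamiltonian cloud chamber model and extended them to
identical particles. A related equation, in which the density of the
particles is observed, had been postulated in \cite{2}. For one free
particle with observed position the localization is well understood
\cite{3,4}. At positive density the problem is different: the record does
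not tell which particle produced it, and the dynamics keeps entangling the
particles.

The basic model is the diffusive reduction equation of \cite[Theorem 4]{1}
in which the observed operators are the occupation numbers
$n_z=c_z^\dagger c_z$ of fermions on the ring $\mathbb{Z}_L$:
\begin{equation}
\D\chi+\Bigl(\I H+\frac{\gamma}{2}\sum_z n_z\Bigr)\chi\,\D t
=\sqrt{\gamma}\sum_z n_z\chi\,\D Y_z,\qquad
H=J\sum_z(c_{z+1}^\dagger c_z+c_z^\dagger c_{z+1}).
\label{model}
\end{equation}
Here $\gamma>0$ and $J\neq0$. The record $Y$ has density $\|\chi(t)\|^2$
with respect to the Wiener measure $\mathrm{P}_0$, and
$\langle\,\cdot\,\rangle_t$ denotes the expectation in the a posteriori
state $\chi(t)/\|\chi(t)\|$.

Cao, Tilloy and De Luca \cite{5} argued that the entanglement in this model
stays bounded for every $\gamma$. Later numerical \cite{6} and
field-theoretical \cite{7} work found instead a critical phase for small
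$\gamma$, in which
$\E|\langle c_z^\dagger c_w\rangle|^2\sim|z-w|^{-2}$ and the entropy is
logarithmic, ending at a Berezinskii--Kosterlitz--Thouless transition.
Replica sigma models \cite{8,9,10} predict that this regime is only a
crossover, which ends at an exponentially large length, as in
two-dimensional Anderson localization. These arguments are not rigorous.
The closest theorem known to us is that of Fidkowski, Haah and Hastings
\cite{11}, who bound the purification time of randomly measured free
fermions. A bound of that kind is compatible with both alternatives.

Here we settle the question. We show in Theorem~\ref{main} that for all
$\gamma>0$ and $p>0$, and every initial Slater determinant,
\begin{equation}
\limsup_{t\to\infty}\E|\langle c_z^\dagger c_w\rangle_t|^2
\leqslant C_p|z-w|^{-p},\qquad
\limsup_{t\to\infty}\E\,\mathsf{S}(\Omega,t)\leqslant C|\partial\Omega|.
\end{equation}
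In these formulas $|z-w|$ is the distance on the ring, $\mathsf S(\Omega,t)$
is the entanglement entropy of a set $\Omega$, and $|\partial\Omega|$ is
the number of bonds leaving it. The constants depend neither on $L$ nor on
the number of particles. We do not prove exponential decay, and we do not
estimate the localization length.

The argument has two parts. In \S\S2--4 we consider the a posteriori
variance of the charge transported in time $t$. It is $O(t)$ and nearly
subadditive, so on most time scales the two halves of a record, read
together, reveal almost nothing more about the current than when read
separately. Because the a posteriori covariances are, up to sign, squares
of real amplitudes, this forces the variance to be $o(t)$ on such scales.
In \S\S5--6 we use this to estimate the numbers of particles in many nested
intervals with almost independent errors, which excludes coherence between
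distant sites.

Several ingredients are known. The use of a reference copy follows
\cite{12}, and Proposition~\ref{pur} is a variant of the estimate in
\cite{11}. The reality of the model is pointed out in \cite{9}. The
favourable sign of correlations of time-antisymmetric functionals goes back
to \cite{13}, the control of currents by the dissipation to \cite{14}, and
the bounding of correlations by imaginary gauge transformations to
\cite{15}. For the standard filtering equations we refer to \cite{16}.

\section{The Two-Layer Reduction Model}

Choose the unit of time so that $\gamma=1/4$. The constants $c,C$ and those
implied by $\lesssim$ depend only on $J$, unless stated otherwise. Until
Proposition~\ref{cut} we assume that $L$ is divisible by $4$. The gauge
transformation $c_z\mapsto(-\I)^zc_z$ turns $-\I H$ into the second
quantization $\D\Gamma(K)$ of the real antisymmetric matrix
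$K_{z+1,z}=-K_{z,z+1}=J$. The propagator $M=M_I$ over a time interval $I$
solves
\begin{equation}
\D M=\Bigl(\D\Gamma(K)-\frac18\sum_zn_z\Bigr)M\,\D t
+\frac12\sum_zn_zM\,\D Y_z .
\label{prop}
\end{equation}
It is real in the occupation basis, and it is the multiplicative second
quantization $\Gamma(m)$ of a real invertible $L\times L$ matrix $m$. We
have $\E_0M^{\top}M=\E_0MM^{\top}=1$, where $\E_0$ is the Wiener
expectation.

Let $\rho$ be the Bernoulli product state of density $\nu\in(0,1)$. It
commutes with all number-conserving operators $O$, and for these we put
$\|O\|^2=\E_0\tr\rho O^\dagger O$. The initial configuration $\eta'$, the
record on $I$, and the configuration $\eta$ found at the end of $I$ have
the joint law
\[
\rho(\eta')\,\langle\eta|M|\eta'\rangle^2\,\mathrm{P}_0(\D Y).
\]
The laws of the records on different intervals are consistent. They define
a record on the whole time axis, stationary in space and time, and we write
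$\mathcal F_I$ for the $\sigma$-algebra of its increments on $I$.

Reversing the order of the increments replaces $M$ by $UM^{\top}U$, where
$U=(-1)^{\sum zn_z}$. Hence the joint law is invariant under \emph{time
reversal}, which reverses the record and exchanges $\eta$ and $\eta'$. For
a function $f$ on the ring put
\[
n(f)=\sum_z f_zn_z,\qquad D(f)=\sum_zf_z(\eta_z-\eta'_z),\qquad
\En(f)=\sum_z|f_{z+1}-f_z|^2 .
\]
The transported charge $D(f)$ is odd under time reversal.

Take two copies of the ring: an upper layer with sites $z$ and variables
$\xi_z=\eta_z$, and a lower layer with sites $y$ and variables
$\xi_y=1-\eta'_y$. The letters $v,w$ run over both layers, and distances
ignore the layer. Functions are identified with diagonal matrices. A
function $f$ on the ring is placed on both layers, and $f^+$, $f^-$ denote
its upper and lower parts. By the Cauchy--Binet formula, for any real $f$
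on the two layers,
\[
\Lambda(f):=\ln\E\bigl[e^{\sum f_w\xi_w}\,\big|\,\mathcal F_I\bigr]
=\ln\frac{\det \mathsf V^{\top}e^f\mathsf V}{\det\mathsf V^{\top}\mathsf V},
\qquad \mathsf V=\begin{pmatrix}\sqrt{\nu/(1-\nu)}\;m\\1\end{pmatrix}.
\]
Let $\Pi_f$ be the orthogonal projection onto the range of
$e^{f/2}\mathsf V$, and write
\[
\Pi=\Pi_0=\begin{pmatrix}\Pi^+&T\\T^{\top}&\Pi^-\end{pmatrix},\qquad
A=TT^{\top},\qquad G=\tfrac12-\Pi^+ .
\]
Let $\partial_f$ be the derivative at $0$ in the direction $f$, extended
linearly to complex $f$, and let $\partial_w$ correspond to the indicator
$E_w$ of $w$. With $e_w$ the coordinate vectors, we have
\begin{equation}
\begin{gathered}
\partial_w\Lambda=\Pi_{ww},\qquad
\partial_f\Pi=(\tfrac12-\Pi)[f,\Pi]=\tfrac12(f\Pi+\Pi f)-\Pi f\Pi,\\
\partial_w\partial_f\Lambda=\sum_v\Pi_{wv}^2(f_w-f_v),\qquad
4|(\partial_f\Pi)e_w|^2=\sum_v\Pi_{wv}^2|f_w-f_v|^2 .
\end{gathered}
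\label{der}
\end{equation}

The matrix $\Pi$ is the correlation matrix of the Slater determinant
spanned by $\mathsf V$, which obeys (\ref{prop}) with operators acting on
the upper layer. For $I=[0,t]$ the innovations
$\D W_z=\D Y_z-\Pi_{zz}\D t$ are independent Wiener processes. With $K$
acting on the upper layer, the filtering equations read
\begin{align}
\D\Pi&=[K,\Pi]\,\D t+\sum_z\Bigl(\partial_z\Pi\,\D W_z
-\tfrac18[E_z,[E_z,\Pi]]\,\D t\Bigr),\label{filt}\\
\D\Lambda(f)&=\sum_z\Bigl((\Pi_f-\Pi)_{zz}\D W_z
-\tfrac12(\Pi_f-\Pi)_{zz}^2\,\D t\Bigr)
+2\tr\bigl(e^{f/2}Ke^{-f/2}\Pi_f\bigr)\D t.\label{cum}
\end{align}
Since $\Pi_f$ is symmetric, the last coefficient equals $\tr[f,K]\Pi_f$
plus terms with at least three commutators with $f$. We shall obtain the
equations for cumulants by differentiating (\ref{cum}). The first of them,
for $\hat D=\E[D(f)|\mathcal F_I]$, is
\begin{equation}
\D\hat D=\tr([f,K]\Pi^+)\,\D t+\sum_z\partial_z\partial_f\Lambda\,\D W_z .
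\label{dhat}
\end{equation}

As the coordinate on the ring we use $x_z=(L/2\pi)e^{2\pi\I z/L}$, so that
$|x_v-x_w|$ is comparable to $|v-w|$. A dot denotes $\partial_x$. Put
\begin{gather*}
A_z=\sum_yT_{zy}^2,\qquad A_y=\sum_zT_{zy}^2,\qquad
P_w=\partial_w\partial_x\Lambda,\\
\beta_w=\sum_v\Pi_{wv}^2|x_w-x_v|^2=4|\dot\Pi e_w|^2 .
\end{gather*}
Time reversal exchanges the upper and lower values of $A_w$, $P_w$ and
$\beta_w$. The means $a(t)=\E A_w$ and $\beta(t)=\E\beta_w$ do not depend
on $w$. Translation invariance, which we shall often use to exchange sums
over $z$ and $y$, gives
\begin{equation}
\E|D(x)-\hat D(x)|^2=L\beta(t),\qquad
\E|D(f)-\hat D(f)|^2\lesssim\beta(t)\En(f).
\label{var}
\end{equation}
Thus $\beta(t)/t$ plays the role of an a posteriori conductivity.

\begin{proposition}\label{pur}
The block $\Pi^-(t)$ is a martingale, and
\begin{equation}
L^{-1}\E\tr A^{1/2}\leqslant 8/t,\qquad a(t)\leqslant4/t,\qquad
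\int_t^\infty\E A_w^2\,\D s\lesssim1/t .
\label{pure}
\end{equation}
If $t'>t$ and the $\zeta_y$ are bounded and
$\mathcal F_{[0,t]}$-measurable, then
\begin{equation}
\E\Bigl|\sum_y\zeta_y\bigl(\Pi_{yy}(t')-\Pi_{yy}(t)\bigr)\Bigr|^2
\leqslant\E\sum_y|\zeta_y|^2A_y(t).
\label{expl}
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{filt}), $\D\Pi^-=-\sum_zT^{\top}E_zT\,\D W_z$. Let
$\lambda_i=(1+\tanh u_i)/2$ be the eigenvalues of $\Pi^-$ and let
$h(\lambda)=\sqrt{\lambda(1-\lambda)}$. The singular values of $T$ are
$s_i=h(\lambda_i)$. If $\psi_i$ are its upper singular vectors, the drift
of $\tr A^{1/2}=\tr h(\Pi^-)$ is
\[
\frac12\sum_{z,i,j}\frac{h'(\lambda_i)-h'(\lambda_j)}{\lambda_i-\lambda_j}
s_i^2s_j^2\psi_i(z)^2\psi_j(z)^2
=-\frac14\sum_{z,i,j}
\frac{\cosh\frac{u_i+u_j}2}{\cosh\frac{u_i-u_j}2}
s_is_j\psi_i(z)^2\psi_j(z)^2 .
\]
The ratio of the hyperbolic cosines is at least $1$ when $u_i$ and $u_j$
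have the same sign. Keeping only these pairs, we bound the drift by
$-\frac18\sum_z((A^{1/2})_{zz})^2$. So $b=\E(A^{1/2})_{zz}$ satisfies
$b'\leqslant-\frac18\E((A^{1/2})_{zz})^2\leqslant-b^2/8$. Since
$A\leqslant A^{1/2}/2$, this gives (\ref{pure}).

The martingale in (\ref{expl}) has quadratic variation rate
\[
\sum_z\Bigl|\sum_y\zeta_yT_{zy}^2\Bigr|^2
\leqslant\sum_y|\zeta_y|^2\sum_zT_{zy}^2A_z .
\]
The nonnegative process $A_y=(\Pi^--(\Pi^-)^2)_{yy}$ has drift
$-\sum_zT_{zy}^2A_z$, and (\ref{expl}) follows.
\end{proof}

\section{Diffusive Bounds and Gluing of Records}

Without conditioning, the observation acts as a dephasing and makes the
transport diffusive. We first translate this into bounds on $\Pi$.

\begin{proposition}\label{diff}
We have $\E|D(f)|^2\lesssim t\En(f)$, and hence $\beta(t)\lesssim t$. For
$R\geqslant1+t$,
\begin{equation}
\sum_{v:|v-w|\geqslant R}\E\,\Pi_{wv}^2\lesssim R^{-1}e^{-cR/(1+t)} .
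\label{tail}
\end{equation}
\end{proposition}

\begin{proof}
Let $f$ be real with $|f_{z+1}-f_z|\leqslant2$. The operator
$M_f=e^{n(f)/2}Me^{-n(f)/2}$ solves (\ref{prop}) with
$K_f=e^{f/2}Ke^{-f/2}$ in place of $K$. We have
$\E e^{D(f)}=\tr\rho O\leqslant\|O\|$ for $O=\E_0M_fM_f^{\top}$, and
\[
\frac{\D O}{\D t}=\D\Gamma(K_f)O+O\,\D\Gamma(K_f)^{\top}
-\frac18\sum_z[n_z,[n_z,O]].
\]
The antisymmetric part of $K_f$ does not change $\|O\|$. The symmetric part
is a combination of the operators
$j_z=c_{z+1}^\dagger c_z+c_z^\dagger c_{z+1}$ with coefficients
$O(|f_{z+1}-f_z|)$. As $j_z$ changes $n_z$, the scalar products of $O$ with
$j_zO$ and $Oj_z$ are at most $2\|O\|\,\|[n_z,O]\|$. The last term
contributes $-\frac18\sum\|[n_z,O]\|^2$. Completing the squares, we get
$\E e^{D(f)}\leqslant e^{Ct\En(f)}$. Expansion at $f=0$ gives the first
assertion.

Let the columns of $\mathsf V_1$ be an orthonormal basis of the range of
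$\Pi$. Since
$\mathsf V_1^{\top}e^{-f}\mathsf V_1\geqslant
(\mathsf V_1^{\top}e^{f}\mathsf V_1)^{-1}$, the product of
$\mathsf V_1^{\top}e^{f}\mathsf V_1$ and
$\mathsf V_1^{\top}e^{-f}\mathsf V_1$ has all eigenvalues at least $1$.
Comparing its trace with its determinant,
\[
\sum_{v,w}\Pi_{wv}^2\bigl(\cosh(f_w-f_v)-1\bigr)
\leqslant e^{\Lambda(f)+\Lambda(-f)} .
\]
The mean of the right side is at most
$(\E e^{2D(f)}\E e^{-2D(f)})^{1/2}\leqslant e^{Ct\En(f)}$. Let $f$ equal
$b=c_1R/(1+t)$ on an interval of length $R/2$ and decrease linearly to $0$
at distance $R/2$ from it. For small $c_1$ we have $Ct\En(f)\leqslant b/2$,
which proves (\ref{tail}) if $b\geqslant1$. For $b<1$ it follows from
$\beta(t)\lesssim t$.
\end{proof}

For a plane wave $\varphi_z=e^{\I kz}$, $k\in(2\pi/L)\mathbb Z$, put
$q_z=\partial_z\partial_{\varphi^+}\Lambda$. By (\ref{der}),
$\Re(\bar\varphi_zq_z)=A_z+\frac12\sum_{z'}\Pi_{zz'}^2
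|\varphi_z-\varphi_{z'}|^2$. Therefore
\begin{equation}
A_z\leqslant|q_z|,\qquad|(\partial_{\varphi^+}\Pi)e_z|^2\leqslant|q_z| .
\label{qdom}
\end{equation}

\begin{proposition}\label{sum}
For $1\leqslant t\leqslant L$ and $k^2t\leqslant1$,
\[
\int_t^{2t}\E|q_z|^2\,\D s\lesssim k^2t+\frac1t,\qquad
\int_0^t\E\bigl(|P_z|^2+A_z\beta_z\bigr)\D s\lesssim t .
\]
\end{proposition}

\begin{proof}
The matrices $j=[\varphi,K]$ and $[j,K]$ are symmetric and traceless, with
norms $O(|k|)$ and $O(k^2)$. For any such matrix $Q$, Jensen's inequality
bounds $\E|\tr Q\Pi^+|^2$ by the second moment of $\D\Gamma(Q)$ in $\rho$,
which is at most $\|Q\|_{\rm HS}^2$. By (\ref{filt}),
\[
\D\tr j\Pi^+=\bigl(\tr[j,K]\Pi^+-\tfrac14\tr j\Pi^+\bigr)\D t
+\sum_zO(|k|)\,\D W_z .
\]
Hence $\int_0^{2t}\tr j\Pi^+\D s$ has second moment
$O(Lk^2t+Lk^4t^2)=O(Lk^2t)$. Now (\ref{dhat}) and Proposition~\ref{diff}
give $\int_0^{2t}\E|\partial_z\partial_\varphi\Lambda|^2\D s\lesssim k^2t$.
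Since $|q_z-\partial_z\partial_\varphi\Lambda|\leqslant A_z$, the first
bound follows from (\ref{pure}). The case $k=2\pi/L$ is the bound for
$P_z$.

Fix $y$ and let $\tau=Te_y$, $f_w=|x_w-x_y|^2$. Then
$\beta_y=-\partial_y\partial_f\Lambda$, and by (\ref{cum}) its drift is
\[
\tau^{\top}[f,K]\tau+\sum_zT_{zy}^2
\Bigl(\beta_z-2\Re\bigl(\overline{(x_z-x_y)}P_z\bigr)\Bigr).
\]
The first term is $O(\sqrt{A_y\beta_y})$, which has bounded mean. Averaging
over $y$, we obtain
\[
\beta'(t)\geqslant\E A_z\beta_z-2\E|P_z|\sqrt{A_z\beta_z}-C
\geqslant\tfrac12\E A_z\beta_z-2\E|P_z|^2-C .
\]
It remains to integrate and use $\beta(t)\lesssim t$.
\end{proof}

Now fix a real $f$ and a set $S$ of sites, possibly the whole ring. Let
$\hat D^S_I$ be the conditional expectation of $D(f)$, for the interval
$I$, given the record in $S\times I$. Let $V_S(|I|)$ be its mean square
error. For two intervals of lengths $s$ and $u$ separated by a gap
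$\sigma$, put
\begin{align*}
F(s,\sigma,u)&=\hat D^S_{[-s-\sigma,u]}-\hat D^S_{[-s-\sigma,-\sigma]}
-\hat D^S_{[0,u]},\\
\mathsf g(s,\sigma,u)&=V_S(s)+V_S(u)-V_S(s+\sigma+u).
\end{align*}

\begin{proposition}\label{glue}
For $0<s,u,h\leqslant r$,
\begin{multline}
\frac1h\int_0^h\E F(s,\sigma,u)^2\D\sigma\leqslant
\frac1h\int_0^h\Bigl(\mathsf g(s,\sigma,u)+\tfrac12\mathsf g(s,\sigma,s)
+\tfrac12\mathsf g(u,\sigma,u)\Bigr)\D\sigma\\
+C\En(f)\bigl(r/h+\sqrt{rh}\bigr).
\label{gain}
\end{multline}
Moreover, for $\ell\geqslant1$ and all $u$,
\begin{equation}
V_S(u)\lesssim u\bigl(V_S(\ell)/\ell+\ell^{-1/4}\En(f)\bigr)+\ell\En(f).
\label{sub}
\end{equation}
\end{proposition}

\begin{proof}
The operator $\mathsf e_I=[n(f),M_I]-\hat D^S_IM_I$ satisfies
$\|\mathsf e_I\|^2=V_S(|I|)$. The operator
$B_{|I|}=\E_0\mathsf e_IM_I^{\top}$ is symmetric, and
$\|B_t\|^2\leqslant V_S(t)\lesssim t\En(f)$ by the Schwarz inequality. Time
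reversal sends $\mathsf e_I$ to $-U\mathsf e_I^{\top}U$, so that
\begin{equation}
\E_0\mathsf e_I^{\top}M_I=-UB_{|I|}U .
\label{odd}
\end{equation}
It also shows that the adjoint of the semigroup
$\mathcal T_tO=\E_0M_{[0,t]}OM_{[0,t]}^{\top}$ is
$O\mapsto U\mathcal T_t(UOU)U$. Put $B_t^\sigma=\mathcal T_{\sigma/2}B_t$,
and let $O^{\rm off}$ denote the off-diagonal part of $O$ in the occupation
basis. Along the semigroup $\|O\|^2$ decreases at the rate
$\frac14\sum\|[n_z,O]\|^2\geqslant\frac12\|O^{\rm off}\|^2$, whence
\begin{equation}
\int_0^\infty\|(B_t^\sigma)^{\rm off}\|^2\D\sigma\leqslant4V_S(t).
\label{off}
\end{equation}

Label the first interval, the gap and the last interval by $1,2,3$. The
Leibniz rule gives
\[
V_S(s+\sigma+u)+\E F^2=
\bigl\|\mathsf e_3M_2M_1+M_3[n(f),M_2]M_1+M_3M_2\mathsf e_1\bigr\|^2 .
\]
The three terms have squared norms $V_S(u)$, $O(\sigma\En(f))$ and
$V_S(s)$. Computing the scalar product of the outer two by (\ref{odd}), we
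find
\begin{equation}
\E F^2\leqslant\mathsf g(s,\sigma,u)
-2\tr\bigl(\rho\,UB_u^\sigma UB_s^\sigma\bigr)+C\En(f)\sqrt{rh}.
\label{cross}
\end{equation}
Since $U$ is diagonal,
$\tr\rho\,UOUO\geqslant\|O\|^2-2\|O^{\rm off}\|^2$ for symmetric $O$. The
case $s=u=t$ of (\ref{cross}) therefore yields
\[
\|B_t^\sigma\|^2\leqslant\tfrac12\mathsf g(t,\sigma,t)
+2\|(B_t^\sigma)^{\rm off}\|^2+C\En(f)\sqrt{rh}.
\]
For general $s,u$ the middle term of (\ref{cross}) is at most
$\|B_s^\sigma\|^2+\|B_u^\sigma\|^2$. With (\ref{off}) this proves
(\ref{gain}).

Taking $s=u=r=t\geqslant1$ and $h=\sqrt t$, we find $\sigma\leqslant\sqrt t$
with $V_S(2t+\sigma)\leqslant2V_S(t)+Ct^{3/4}\En(f)$. Iteration gives times
$t_0=\ell$, $2t_j\leqslant t_{j+1}\leqslant3t_j$, such that
$V_S(t_j)/t_j\leqslant V_S(\ell)/\ell+C\ell^{-1/4}\En(f)$. Any $u$ is a sum
of the $t_j$, each used at most twice, and a remainder less than $\ell$. By
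the Leibniz rule $\sqrt{V_S}$ is subadditive, and (\ref{sub}) follows.
\end{proof}

\section{Vanishing of the A Posteriori Conductivity}

We now choose the time scale at random. Let $n\to\infty$ along with
arbitrary $L_n\geqslant n^3$ and $\nu_n\in(0,1)$. Let $r$ have density
$1/(r\ln n)$ on $[n,n^2]$. Given $r$, let $t$ and $u$ be independent and
uniform on $[r,2r]$ and $[r/4,r/2]$. The expectation $\Eb$ includes these
and any further auxiliary variables, all independent of the record. We call
a quantity \emph{negligible} if it tends to zero in probability, and
\emph{tight} if it is bounded in probability.

By Propositions \ref{pur}--\ref{sum}, at the times $t$ and $u$ the
variables $|P_w|^2$, $(rA_w)^2$, $\beta_w/r$ and $A_w\beta_w$ have bounded
means. At the time $t$ so does $|rq_z|^2$, for any choice $k=k(r)=O(1/r)$.
We shall also use the following property of $r$.

\medskip\noindent
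$(*)$ The total variation distance between the laws of $\alpha r+\sigma$
and $r$ tends to zero, uniformly for $0\leqslant\sigma\leqslant\sqrt n$ and
$\alpha$ in compact subsets of $(0,\infty)$.

\begin{proposition}\label{conv}
For a lower site $y$, the difference $P_y(t)-P_y(u)$ is negligible.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{glue} to the whole ring and to the real and
imaginary parts of $f=x$, with $h=\sqrt n$. The sum of the two errors is
$L\beta(t)$, and $\beta(t)/t$ is bounded. By $(*)$ the $\Eb$-mean of the
right side of (\ref{gain}), divided by $Lr$, tends to zero when $s$ and $u$
are fixed multiples of $r$. Hence
\begin{equation}
\Eb\,\frac{|F(s,\sigma,s')|^2}{Lr}\to0
\label{nogain}
\end{equation}
for $s,s'$ uniform on $[r/8,2r]$ and $\sigma$ uniform on $[0,\sqrt n]$.

Fix $r,s,\sigma$ and let $u$ run over an interval $[u_0,u_1]$. Objects with
a tilde refer to $[-s-\sigma,u]$, and those without to $[0,u]$. Define
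\begin{gather*}
\Delta_z=\E[\tilde P_z-P_z|\mathcal F_{[0,u]}],\qquad
\zeta_z=\frac{\bar\Delta_z}{1+rA_z},\qquad
\mathcal I=\int_{u_0}^{u_1}\sum_z\E\frac{|\Delta_z|^2}{1+rA_z}\,\D u,\\
Z_u=\int_{u_0}^u\sum_z\zeta_z\,\D W_z,\qquad
\varrho_u=\sum_z\zeta_z(\tilde\Pi-\Pi)_{zz},
\end{gather*}
and $F_u=F(s,\sigma,u)-F(s,\sigma,u_0)$. The time reversal of
Proposition~\ref{pur} gives $\E[\tilde\Pi^+|\mathcal F_{[0,u]}]=\Pi^+$ and
$\int\E|\varrho_u|^2\D u\leqslant\mathcal I/r$. Also
$\E|Z_{u_1}|^2\leqslant\mathcal I$.

The process $F_u$ is the difference of the increments of two solutions of
(\ref{dhat}). Multiply each by $Z_u$ and apply It\^o's formula in its own
filtration, noting that
$\D Z=\sum\zeta_z\D\tilde W_z+\varrho_u\D u$. The Hamiltonian drifts cancel
in the mean, and $\varrho_u$ is orthogonal to $\mathcal F_{[0,u]}$.
Therefore
\[
\E F_{u_1}Z_{u_1}=\mathcal I+\int_{u_0}^{u_1}\E F_u\varrho_u\,\D u,
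\qquad\text{and so}\qquad
\mathcal I\leqslant2\E|F_{u_1}|^2+\frac2r\int_{u_0}^{u_1}\E|F_u|^2\D u .
\]
Average over $u_0\in[r/8,r/4]$ and $u_1\in[r/2,r]$. By (\ref{nogain}) and
the tightness of $rA_z$, the variable $\Delta_z$ at the random time $u$ is
negligible.

Given $r$ and $u$, the law of $t-u$ has a bounded density with respect to
that of $s+\sigma$. Reversing time, we see that
$\E[P_y(t)|\mathcal F_{[0,u]}]-P_y(u)$ is negligible. Its second moment is
bounded, so it tends to zero in the mean.

Let $\Phi(p)=\sqrt{1+|p|^2}$. By $(*)$ and the bounded second moments,
$\Eb\Phi(P_y(t))-\Eb\Phi(P_y(u))\to0$. As $\nabla\Phi$ is bounded, the
nonnegative variable
\[
\Phi(P_y(t))-\Phi(P_y(u))-\nabla\Phi(P_y(u))\cdot(P_y(t)-P_y(u))
\]
has mean tending to zero. Strict convexity and tightness finish the proof.
\end{proof}

A process that hardly moves has little noise, in the following sense. Let
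$\D X=b\,\D t+\sum_zg_z\D W_z$ on $[r,2r]$, with coefficients bounded for
each $n$.

\medskip\noindent
$(**)$ If $X(t)$ is negligible and $\Eb(|X(t)|+r|b(t)|)$ is bounded, then
$r\sum_z|g_z(t)|^2$ is negligible.

\medskip\noindent
To see this we may take $X$ real. Apply It\^o's formula to
$\theta(t)(\sqrt{\delta^2+X^2}-\delta)$, where
$\theta(t)=(t-r)(2r-t)/r^2$. It gives
$\Eb\,\theta(t)1_{|X(t)|\leqslant\delta}\,r\sum g_z(t)^2=O(\delta)$
uniformly in $n$, and $\delta>0$ is arbitrary.

In the rest of this section matrices are taken at the random time $t$.

\begin{proposition}\label{tdot}
Fix $\Theta\geqslant1$, and let $z$ be uniform among the upper sites with
$|z-y|\leqslant\Theta r$. Then $\Eb|\dot T_{zy}|\to0$.
\end{proposition}

\begin{proof}
Since $\sum_z|\dot T_{zy}|^2\leqslant\beta_y$, the variable $\dot T_{zy}$
has bounded second moment. It suffices to show that it is negligible. Put
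$\tau=Te_y$, and recall that $\partial_z\partial_y\Lambda=-T_{zy}^2$.

By (\ref{cum}), $P_y$ has noise coefficients $-2T_{zy}\dot T_{zy}$ and
drift $-\tau^{\top}[x,K]\tau+\sum_zT_{zy}^2P_z$. The mean modulus of the
drift is at most $Ca(t)+\E A_z|P_z|$. Thus $(**)$ applies to $P_y-P_y(u)$,
and
\begin{equation}
r\sum_z|T_{zy}\dot T_{zy}|^2\quad\text{is negligible.}
\label{first}
\end{equation}

We must exclude that $T$ and $\dot T$ have disjoint supports. Fix
$0<\kappa<1/(2\Theta)$, let $k$ be the wave number nearest to $\kappa/r$,
and let a prime denote $\partial_{\varphi^+}$. Consider
\[
X=\partial_y\partial_x\partial_{\varphi^+}\Lambda
=-2\sum_z\varphi_zT_{zy}\dot T_{zy}.
\]
It is bounded by $\sqrt{A_y\beta_y}$, which has bounded mean. For any fixed
$\Theta'$ the terms with $|z-y|\leqslant\Theta'r$ have a negligible sum by
(\ref{first}), and the others contribute $O(\beta_y/\Theta'r)$. So $X$ is
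negligible. By (\ref{cum}) its drift is
\[
-2\tau^{\top}[\varphi,K]\dot\tau-2\tau^{\top}[x,K]\tau'
+\sum_z\bigl(T_{zy}^2\dot q_z+2q_zT_{zy}\dot T_{zy}
+2P_zT_{zy}T'_{zy}\bigr),
\]
where $T'=G\varphi T$. The first two terms are
$O(k\sqrt{A_y\beta_y}+A_y)$. By (\ref{der}) and (\ref{qdom}) we have
$|\dot q_z|\lesssim\sqrt{|q_z|\beta_z}$ and
$\sum_y|T'_{zy}|^2\leqslant|q_z|$. Exchanging the sums over $z$ and $y$, we
bound the mean modulus of the remaining terms by
\[
C\,\E|q_z|\bigl(\sqrt{A_z\beta_z}+|P_z|\bigr).
\]
Hence $(**)$ applies to $X$, and
\begin{equation}
r\sum_z|T'_{zy}\dot T_{zy}+T_{zy}\dot T'_{zy}|^2\quad\text{is negligible.}
\label{second}
\end{equation}

Now take $z$ at random. By (\ref{first}) and (\ref{second}), both
$rT_{zy}\dot T_{zy}$ and $r(T'_{zy}\dot T_{zy}+T_{zy}\dot T'_{zy})$ are
negligible. The entry of $\dot T'=-\dot\Pi^+\varphi T+G\varphi\dot T$ is
tight: that of the first term is at most $\sqrt{\beta_zA_y}$, and the
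$y$th column of the second has squared norm at most $\beta_y$. Multiply the
second negligible variable by $\dot T_{zy}$, the first by $\dot T'_{zy}$,
and subtract. It follows that
$r(\partial_{\varphi^+}T)_{zy}\dot T_{zy}^2$ is negligible. By time
reversal the same holds for $\varphi^-$, and hence for
$\varphi=\varphi^++\varphi^-$.

Finally we approximate $x$ by $\varphi$. Choose complex $b_0,b_1$ so that
$g=x-b_0-b_1\varphi$, as a function of a real variable, vanishes at the
positions of $z$ and $y$ (to second order if they coincide). Since
$k|z-y|\leqslant1$ for large $n$, we have $|b_1|\leqslant2/k$, and the
second derivative of $g$ is at most $3k$ in modulus. Thus
$|g_w|\lesssim k|w-z||w-y|$, and
\[
|(\partial_gT)_{zy}|=\Bigl|\sum_w\Pi_{zw}g_w\Pi_{wy}\Bigr|
\lesssim k\sqrt{\beta_z\beta_y}.
\]
As $\dot T=b_1\partial_\varphi T+\partial_gT$, the variable
$|\dot T_{zy}|^3$ is at most $Ck\sqrt{\beta_z\beta_y}\,|\dot T_{zy}|^2$ plus
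a negligible term. So $|\dot T_{zy}|$ is at most
$C\kappa(\beta_z+\beta_y)/r$ plus a negligible term. Let $\kappa\to0$.
\end{proof}

\begin{theorem}\label{cond}
For all $\varepsilon>0$ and $\ell_0\geqslant1$ there are $\ell_1$ and $L_0$
with the following property. For every $L\geqslant L_0$ divisible by $4$
and every $\nu\in(0,1)$ there is $\ell\in[\ell_0,\ell_1]$ such that
$\beta(\ell)\leqslant\varepsilon\ell$.
\end{theorem}

\begin{proof}
Put $G^-=\frac12-\Pi^-$. The identity $\Pi^2=\Pi$ gives $GT=-TG^-$ and
$G^2=\frac14-A$, while (\ref{der}) gives $\dot T=GxT+TxG^-$. Consequently
\begin{equation}
G\dot TT^{\top}-T\dot T^{\top}G=G^2xA-AxG^2=\tfrac14[x,A].
\label{comm}
\end{equation}
Consider $\mathsf p(k)=L^{-1}\E\sum_{z,z'}A_{zz'}^2e^{\I k(z-z')}$. It is
nonnegative by the Schur product theorem, and its sum over the $L$ wave
numbers is $L\,\E A_z^2$. Let $k_1=2\pi/L$ and
$Q_{zz'}=e^{\I kz}A_{zz'}e^{-\I(k+k_1)z'}$. By (\ref{comm}),
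\begin{equation}
\frac{\mathsf p(k+k_1)-\mathsf p(k)}{k_1}
=\frac1L\E\sum_{z,z'}[x,A]_{zz'}Q_{zz'}
=\frac4L\E\sum_{z,y}\dot T_{zy}\bigl(G(Q-Q^{\top})T\bigr)_{zy}.
\label{slope}
\end{equation}
Fix $\kappa\geqslant1$. We claim that the $\Eb$-mean of the modulus of
(\ref{slope}) tends to zero, uniformly over all choices
$0\leqslant k(r)\leqslant\kappa/r$.

Both $GQT$ and $GQ^{\top}T$ have the form
$\mathsf R=(G\varphi T)T^{\top}\tilde\varphi T$, with plane waves $\varphi$,
$\tilde\varphi$ of wave numbers at most $2\kappa/r$ in modulus. By
(\ref{qdom}),
\[
|\mathsf R_{zy}|^2\leqslant|q_z|A_y,\qquad
\sum_y|\mathsf R_{zy}|^2\leqslant|q_z|,\qquad
\sum_z|\mathsf R_{zy}|^2\leqslant A_y .
\]
The Leibniz rule gives
$\|[x,\mathsf R]\|_{\rm HS}^2\lesssim\sum_w\beta_w$. Call a pair $(z,y)$
exceptional if $r|q_z|>\Theta$, or $rA_y>\Theta$, or $|z-y|>\Theta r$. The
moment bounds at the beginning of this section imply
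\[
\Eb\,\frac rL\sum_{\rm exceptional}|\mathsf R_{zy}|^2
\lesssim\frac{\kappa^2}{\Theta}.
\]
By the Schwarz inequality these pairs contribute $O(\kappa\Theta^{-1/2})$
to (\ref{slope}). For the other pairs $|\mathsf R_{zy}|\leqslant\Theta/r$,
and their contribution tends to zero by Proposition~\ref{tdot}. As $\Theta$
is arbitrary, the claim follows.

Summing (\ref{slope}), we get $\Eb\,r|\mathsf p(k)-\mathsf p(0)|\to0$
uniformly for $0\leqslant k\leqslant\kappa/r$. The average of
$r\mathsf p(k)$ over these $k$ is at most $2\pi r^2\E A_z^2/\kappa$. Letting
$n\to\infty$ and then $\kappa\to\infty$, we obtain
$\Eb\,r\mathsf p(0)=\Eb\,rL^{-1}\tr A^2\to0$. H\"older's inequality
$\tr A\leqslant(\tr A^2)^{1/3}(\tr A^{1/2})^{2/3}$ and (\ref{pure}) now give
$\Eb\,ra(t)\to0$. Since $L_n$ and $\nu_n$ were arbitrary,
\begin{equation}
\min_{n\leqslant s\leqslant2n^2}s\,a(s)\to0
\quad\text{uniformly in }L\geqslant n^3\text{ and }\nu .
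\label{fast}
\end{equation}

For $s\leqslant\ell$ the martingale property gives
$\E|(\Pi^-(\ell)-\Pi^-(s))e_y|^2=a(s)-a(\ell)$. Split the sum defining
$\beta_y(\ell)$ at the distance $\Theta\ell$, $\Theta\geqslant2$, and use
(\ref{tail}) for the far part. This yields
\[
\beta(\ell)\lesssim s+\Theta^2\ell^2a(s)+\ell e^{-c\Theta}.
\]
Choose first $\Theta$ and the ratio $\ell/s$ large, depending on
$\varepsilon$. Then choose $n\geqslant\ell_0$ large and $s$ according to
(\ref{fast}).
\end{proof}

\section{Local Observation and Cutting of the Chain}

Theorem~\ref{cond} concerns the record of the whole ring. To use it on many
scales at once we need estimates that use only a part of the record. For
$R\leqslant L/20$ put
\[
f^R_z=\min\{1,(2-|z|/R)_+\},\qquad
S^R=\{z:R/2\leqslant|z|\leqslant3R\},
\]
and let $Y_I(f)$ be the increment of $\sum f_zY_z$ over $I$.

\begin{proposition}\label{loc}
For $0<\delta<1$ there is $R(\delta)$ such that the following holds for
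$R\geqslant R(\delta)$, $f=f^R$, $S=S^R$, $t=R/\delta$, and all $\nu$.
For $u\leqslant t$ we have $V_S(u)\lesssim\delta$. Moreover, there is a
function $Z$ of the record in $S\times[0,t]$ such that
\begin{equation}
\E\Bigl(\sum_zf_z\eta_z-t^{-1}Y_{[0,t]}(f)-Z\Bigr)^2\lesssim\delta .
\label{count}
\end{equation}
\end{proposition}

\begin{proof}
Take $\ell\leqslant\ell_1$ from Theorem~\ref{cond} with
$\varepsilon=\delta^2$ and $\ell_0=\delta^{-8}$. We first show that
$\hat D(f)$ for the interval $[0,\ell]$ is approximated by a function of
the record in $S$, with mean square error $o(1/R)$.

Let $\tilde\Pi$ be the projection computed from the actual record as if
only the sites of $S$ were coupled to the apparatus. It solves (\ref{filt})
with the sum restricted to $z\in S$ and with $\D W_z$ replaced by
$\D Y_z-\tilde\Pi_{zz}\D t$. Let $\Sigma=\{R\leqslant|z|\leqslant2R\}$ and
put
\[
\Xi=\Pi-\tilde\Pi,\qquad
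\omega_w=e^{-\operatorname{dist}(w,\Sigma)/\sqrt R},\qquad
|Q|_\omega=\|Q\omega^{1/2}\|_{\rm HS}.
\]
By (\ref{tail}), $\sum_w\Pi_{zw}^2\omega_w\leqslant e\,\omega_z+\epsilon_z$,
where $\E\sum_z\epsilon_z\lesssim Re^{-c\sqrt R/\ell_1}$.

We estimate the terms in the equation for $\Xi$. The Hamiltonian term and
the dephasing in $S$ are $O(|\Xi|_\omega)$. For $z\in S$ the noise
coefficient is
$\frac12(E_z\Xi+\Xi E_z)-\Xi E_z\Pi-\tilde\Pi E_z\Xi$, and the squared
norms of these sum to $O(|\Xi|_\omega^2+\sum\epsilon_z)$. The difference
of the innovations produces the drift $-\partial_g\tilde\Pi$ with
$g_z=1_S(z)\Xi_{zz}$. Its squared norm has the same bound, since
$g\tilde\Pi=g\Pi-g\Xi$. The terms with $z\notin S$ involve only $\Pi$, and
their squared norms total $O(\sum_{z\notin S}(\omega_z+\epsilon_z))$. By
Gronwall's inequality,
\[
\sup_{s\leqslant\ell}\E|\Xi(s)|_\omega^2
\lesssim e^{C\ell_1}Re^{-c\sqrt R/\ell_1}.
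\]

In (\ref{dhat}) keep only the sites $z$ within $R^{3/4}$ of $\Sigma$, and
replace $\Pi$ by $\tilde\Pi$, also in the innovations. On the retained
sites $\omega_z\geqslant e^{-R^{1/4}}$, and each coefficient changes by
$O(|\Xi e_z|)$. By (\ref{der}), the omitted coefficients involve only
entries of $\Pi$ at distance at least $R^{3/4}$ with one index in the
support of $f$, which are controlled by (\ref{tail}). The result depends
only on the record in $S$, and the error is smaller than any power of
$1/R$.

Since $\En(f)\lesssim1/R$, (\ref{var}) now gives
$V_S(\ell)\lesssim\delta^2\ell/R$ for large $R$. By (\ref{sub}),
$V_S(u)\lesssim(\delta^2u+\ell_1)/R\lesssim\delta$.

For the second assertion consider
\[
O_t=Y_{[0,t]}(f)M_{[0,t]}-\int_0^tM_{[s,t]}\,n(f)\,M_{[0,s]}\,\D s .
\]
It solves (\ref{prop}) with the additional term
$\sum f_zM\,\D Y_z-\frac12n(f)M\,\D t$. The mixed terms in It\^o's formula
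for $\|O_t\|^2$ cancel, so $\|O_t\|^2=t\sum f_z^2$. With
$Z=t^{-1}\int_0^t\hat D^S_{[s,t]}\D s$ we have
\[
\bigl(n(f)-t^{-1}Y_{[0,t]}(f)-Z\bigr)M_{[0,t]}
=\frac1t\int_0^t\mathsf e_{[s,t]}M_{[0,s]}\,\D s-\frac{O_t}{t}.
\]
The squared norm of the left side is the left side of (\ref{count}), and
both terms on the right have squared norm $O(\delta)$.
\end{proof}

The independence of different scales will come from the next statement. In
it $L$ is arbitrary, and the bonds outside $\Delta$ may carry phases or may
have been removed.

\begin{proposition}\label{cut}
Let $\Delta$ be an interval of $R$ sites, and fix the initial
configuration. Consider the joint law, over a time $t$, of the record
outside $\Delta$, of the process $\sum_{z\in\Delta}Y_z$, and of the final
configuration outside $\Delta$. For every $p$ and all $R\geqslant R_p$,
removing the central bond of $\Delta$ changes this law in total variation
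by at most $C_pt^2(t/R^2+1/R)^p$.
\end{proposition}

\begin{proof}
Let $\bar n=R^{-1}\sum_\Delta n_z$. In (\ref{prop}) replace
$\sum_\Delta n_z\D Y_z$ by
\[
\bar n\sum_{z\in\Delta}\D Y_z+\I\sum_{z\in\Delta}(n_z-\bar n)\,\D Y'_z ,
\]
where the $Y'_z$ are independent Wiener processes. Averaging over $Y'$
produces the same Lindblad term as averaging over the discarded part of the
record, so the law in question is unchanged. Let $\chi$ and $\chi^c$ be the
solutions with and without the central bond.

Let $\mathsf u$ be the unitary propagator on $\ell^2(\Delta)$ of the
Stratonovich equation
$\D\mathsf u=(K_\Delta\D t+\frac\I2\operatorname{diag}\D Y')\circ\mathsf u$,
where $K_\Delta$ contains the bonds inside $\Delta$. Let $\mathsf u^c$ be
the same propagator without the central bond, and put
$\mathsf W=\Gamma(\mathsf u(\mathsf u^c)^{-1})$. This unitary commutes with
$\bar n$ and with the even operators outside $\Delta$. Therefore
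$\mathsf W\chi^c$ gives the same law as $\chi^c$. It solves the equation
for $\chi$ with the additional drift
$[\mathsf W,\D\Gamma(K_\partial)]\chi^c$, where $K_\partial$ contains the
two bonds leaving $\Delta$.

By Duhamel's formula the operator norm of this commutator at time $s$ is at
most $C\sum\int_0^s|\mathsf u_{[s',s]}(z,z')|\D s'$, summed over the
endpoints $z$ of $\Delta$ and the endpoints $z'$ of the central bond. For
fixed $Y'$ the equations preserve the mean square norm. Hence
\[
\bigl(\E_0\|\chi-\mathsf W\chi^c\|^2\bigr)^{1/2}
\lesssim t^2\max_{z,z'}\sup_{s\leqslant t}
\bigl(\E_0|\mathsf u_{[0,s]}(z,z')|^2\bigr)^{1/2},
\]
and the left side bounds the total variation distance.

It remains to estimate the probability that one dephased particle travels
from the centre to an end. Write $\langle\,\cdot\,\rangle$ for its averaged
expectation. For a function $h$,
\[
\frac{\D}{\D s}\bigl\langle h+4[h,K_\Delta]\bigr\rangle
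=4\bigl\langle[[h,K_\Delta],K_\Delta]\bigr\rangle .
\]
Let $h_0=1$. Choose cutoffs $0\leqslant h_1,\dots,h_{2p}\leqslant1$ that
vanish near the centre, equal $1$ near the ends, and have first and second
differences $O_p(R^{-1})$ and $O_p(R^{-2})$, with $h_{j-1}=1$ within
distance $2$ of the support of $h_j$. Then
\[
\sup_{s\leqslant t}\langle h_j\rangle\leqslant
C_p(t/R^2+1/R)\sup_{s\leqslant t}\langle h_{j-1}\rangle .
\]
Iterating $2p$ times completes the proof.
\end{proof}

\section{Spontaneous Localization and the Area Law}

We return to equation (\ref{model}) on a ring of any length, with a fixed
number $N$ of particles. Let $\mathsf S_\alpha(\Omega,t)$ be the R\'enyi
entropy of order $\alpha$ of the a posteriori state restricted to
$\Omega\subset\mathbb Z_L$. For $\alpha=1$ it is the von Neumann entropy.

\begin{theorem}\label{main}
Let $\gamma>0$ and $J\ne0$. For all $p>0$ and $\alpha>0$ there are
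constants $C_p$ and $C'_\alpha$, depending otherwise only on $J/\gamma$,
such that the following holds for all $L$ and $N$.

{\rm(a)} If the initial state is a uniformly distributed configuration of
$N$ particles, then for all $t\geqslant0$, $z\neq w$ and $\Omega$,
\[
\E|\langle c_z^\dagger c_w\rangle_t|^2\leqslant C_p|z-w|^{-p},\qquad
\E\,\mathsf S_\alpha(\Omega,t)\leqslant C'_\alpha|\partial\Omega| .
\]

{\rm(b)} For every initial $N$-particle vector the first bound holds for
the upper limit as $t\to\infty$. If the vector is a Slater determinant, so
does the second.
\end{theorem}

\begin{proof}
We may assume that $0<N<L$, that $z=0$, and that $d=|w|$ is large in terms
of a small $\delta$ to be chosen at the end. Put $\nu=N/L$ and
$R_k=16^kd^{2/3}$ for $0\leqslant k\leqslant n$, where $n$ is the largest
index with $R_n\leqslant d/20$. Then $n\geqslant c\ln d$. Let
$f^k=f^{R_k}$ and $t_k=R_k/\delta$.

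\emph{The test.} Take the estimates of Proposition~\ref{loc} on an
auxiliary ring of length $4L$ and density $\nu$. They are functions of the
record in $S^{R_k}$, so they can be applied to the record on our ring. For
$1\leqslant k\leqslant n$ define
\[
\varepsilon_k=
\begin{cases}
\sum_zf^k_z\eta_z-t_k^{-1}Y_{[t-t_k,t]}(f^k)-Z_k,&t_k\leqslant t,\\[2pt]
\sum_zf^k_z(\eta_z-\eta'_z)-Z_k,&t_k>t .
\end{cases}
\]
In the first case $Z_k$ is the function in (\ref{count}) applied to the
last $t_k$ units of time. In the second it is $\hat D^S_{[0,t]}$ with
$S=S^{R_k}$.

Given $\eta'$ and the record, call $\eta$ good if $|\varepsilon_k|<1/2$ for
more than half of the indices $k$, and bad otherwise. Moving a particle
from $w$ to $0$ increases every $\varepsilon_k$ by $1$. Hence
$c_0^\dagger c_w$ has no matrix element between two good configurations,
and the Schwarz inequality gives
\begin{equation}
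\E|\langle c_0^\dagger c_w\rangle_t|^2
\leqslant4\,\mathrm P(\eta\text{ is bad}).
\label{bad}
\end{equation}
The uniform state of $N$ particles is stationary in the mean. In estimating
this probability we may therefore assume $t\leqslant d/\delta$.

\emph{Cutting.} For $0\leqslant k\leqslant n$, remove the central bond of
each of the two intervals that form $\{3R_k<|z|<8R_k\}$. Every $f^j$ is
constant on these intervals and every $S^{R_j}$ avoids them. So the
$\varepsilon_j$ are functions of the data in Proposition~\ref{cut}, the
final number of particles in $\Delta$ being determined by conservation.
Since $t/R_k^2\leqslant d^{-1/3}/\delta$, the cuts change their joint law
by less than any power of $1/d$. The same is true on the auxiliary ring.

Let $\Omega_k$ be the interval about $0$ bounded by the two cuts of index
$k$. After cutting, the $\varepsilon_j$ depend only on the isolated system
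in $\Omega_n$, and $|\Omega_n|\leqslant L/2$. The law of $\eta'$ on
$\Omega_n$ is at most a constant times the Bernoulli law. Indeed, the ratio
is a point probability of the binomial law with $L-|\Omega_n|$ trials,
divided by the largest point probability of that with $L$ trials. It thus
suffices to treat the cut system with the Bernoulli initial state, which is
the same for both rings.

\emph{Independence.} In this system the shells
$\Omega_k\setminus\Omega_{k-1}$ are independent, and the number $N_k$ of
particles in $\Omega_{k-1}$ is conserved. Write
$\varepsilon_k=\varepsilon'_k+\varepsilon''_k$, where
\[
\varepsilon'_k=N_k-t_k^{-1}Y_{[t-t_k,t]}(1_{\Omega_{k-1}})
\quad\text{if }t_k\leqslant t,
\]
and $\varepsilon'_k=0$ otherwise. The variable $\varepsilon''_k$ depends
only on the $k$th shell, so the $\varepsilon''_k$ are independent.

Given $\eta'$, the process $\sum_{\Omega_{k-1}}Y_z(s)-N_ks$ is a sum of
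innovations. Hence the nonzero $\varepsilon'_k$ form a centred Gaussian
vector with covariances $|\Omega_{j-1}|/t_k\lesssim\delta16^{j-k}$ for
$j\leqslant k$. Its covariance matrix has norm $O(\delta)$.
Propositions~\ref{loc} and~\ref{cut} give
$\mathrm P(|\varepsilon_k|\geqslant1/8)\lesssim\delta$, and therefore
$\mathrm P(|\varepsilon''_k|\geqslant1/4)\lesssim\delta$.

If $\eta$ is bad, then either at least $n/4$ of the $|\varepsilon''_k|$ or
at least $n/4$ of the $|\varepsilon'_k|$ are not less than $1/4$. In the
second case $\sum(\varepsilon'_k)^2\geqslant n/64$. The probability that
$\eta$ is bad is thus at most
\[
2^n(C\delta)^{n/4}+2^ne^{-cn/\delta}.
\]
Since $n\geqslant c\ln d$, this is less than $d^{-p}$ once $\delta$ is
small in terms of $p$. With (\ref{bad}) this proves the first bound in (a).

\emph{Other initial states.} For $t>d/\delta$ the test does not use
$\eta'$, and (\ref{bad}) holds for any initial vector. Its right side is a
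linear function of the averaged state at time $t-d/\delta$. That state
converges to the uniform one. Indeed, its Hilbert--Schmidt norm does not
increase, and a limit trajectory, having constant norm, stays diagonal. It
then commutes with $H$, which connects all the configurations of $N$
particles. This proves the first bound in (b).

\emph{Entropy.} Equation (\ref{model}) preserves Slater determinants. Let
$s_i$ be the singular values of the matrix
$(\langle c_z^\dagger c_w\rangle_t)_{z\in\Omega,\,w\notin\Omega}$. Then
$\mathsf S_\alpha$ is the sum of the R\'enyi entropies of two-point laws
$(\lambda_i,1-\lambda_i)$ with $\lambda_i(1-\lambda_i)=s_i^2$. Each of
these is $O_\alpha(s_i^\theta)$, where $\theta=\min\{\alpha,1\}$. The
$\theta$th power of the Schatten quasinorm is subadditive, so
\[
\mathsf S_\alpha(\Omega,t)\leqslant C_\alpha\sum_is_i^\theta
\leqslant C_\alpha\sum_{z\in\Omega,\,w\notin\Omega}
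|\langle c_z^\dagger c_w\rangle_t|^\theta .
\]
At most $d|\partial\Omega|$ of these pairs are at distance $d$. The bounds
for the entropy follow from those for the correlations with $p>4/\theta$.
\end{proof}

\end{document}
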